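\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[lemma]{Definition}
\newtheorem{rem}[lemma]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\aut}{\mathrm{aut}}
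\newcommand{\Etop}{E^{\mathrm{top}}}

\begin{document}
\title{A bounded domain with unbounded autonomous norm.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The autonomous norm is known to be unbounded on surfaces of finite area and bounded on $\R^{2n}$. We show that it is unbounded on a bounded domain in $\R^{2n}$, for every $n\geq2$. To this end we construct infinitely many Hofer-Lipschitz quasimorphisms that vanish on all autonomous diffeomorphisms, and prove a uniform bound for the boundary depth of autonomous Hamiltonians in non-simple homotopy classes.
\end{abstract}

\tableofcontents

\section{Introduction and results.}

Let $(Y,\omega)$ be a connected symplectic manifold and let $\Ham(Y)$ be the group of diffeomorphisms generated by compactly supported Hamiltonians. An element of $\Ham(Y)$ is called {\it autonomous} if it is generated by a time-independent Hamiltonian. Autonomous elements generate the group, and the {\it autonomous norm} is the corresponding word norm,
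\[
\|\varphi\|_{\aut}:=\min\{k:\ \varphi=\varphi_1\cdots\varphi_k,\ \text{each }\varphi_i\text{ autonomous}\}.
\]
The first question about this conjugation-invariant norm is whether it is bounded. It was shown to be unbounded on the sphere by Gambaudo and Ghys \cite{GG}, on the disc by Brandenbursky and K\k{e}dra \cite{BKdisc}, on hyperbolic surfaces by Brandenbursky \cite{Br}, and on the torus by Brandenbursky, K\k{e}dra and Shelukhin \cite{BKS}. These proofs use the fact that an autonomous flow on a surface moves almost every non-fixed point along a simple closed curve. Nothing of this kind is true in higher dimensions, where autonomous flows can be chaotic. On Euclidean space the answer is the opposite one:

\begin{thm*}[Brandenbursky--K\k{e}dra, \cite{BK}]
Every element of $\Ham(\R^{2n})$ is a product of three autonomous diffeomorphisms.
\end{thm*}

A related line of work concerns Hofer's metric $d_H$. Polterovich and Shelukhin \cite{PS16} found Hamiltonian diffeomorphisms that are arbitrarily Hofer-far from the autonomous ones, on certain manifolds of every dimension; see also \cite{Wang} and the references there. Their obstruction applies to a single autonomous factor. On the two-sphere, Buhovsky, Feuerstein, Polterovich and Shelukhin \cite{BFPS} observed that certain combinations of Hofer-Lipschitz quasimorphisms vanish on all autonomous diffeomorphisms. In dimensions greater than two, we know of no example in the literature in which the autonomous norm is unbounded. In what follows we give such an example inside $\R^{2n}$.

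\subsection{The autonomous norm of a bounded domain.}
Fix $n\geq2$. Let $P\subset\R^2$ be an open disc of area at least $10^4$ with two points removed, and let $B\subset\R^{2n-2}$ be the open ball of capacity $1$. Thus $P\times B$ is obtained from a bounded convex domain by removing two parallel subspaces of codimension two.

\begin{thm}\label{thm:norm}
The autonomous norm on $\Ham(P\times B)$ is unbounded. Moreover:
\begin{itemize}
\item There exist $\varphi\in\Ham(P\times B)$ and $c,C>0$ such that
\[
d_H(\varphi^j,\varphi_1\cdots\varphi_k)\geq c\,j-C\,k
\]
for all $j,k\geq1$ and all autonomous $\varphi_1,\dots,\varphi_k$.
\item For every $d$, the metric space $\Z^d$ embeds quasi-isometrically into $\Ham(P\times B)$ equipped with the autonomous metric.
\end{itemize}
\end{thm}

We identify $B$ with the complement of a hyperplane in $\CP^{n-1}$. Throughout the paper, a line in a complex projective space has area $1$. Theorem~\ref{thm:norm} holds for $P\times\CP^{n-1}$ as well, with the same proof.

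\begin{rem}
The constant $10^4$ is not optimal. The two punctures, on the other hand, are essential for our method, which does not apply to the round ball or to $\CP^n$.
\end{rem}

\subsection{Quasimorphisms that vanish on autonomous diffeomorphisms.}
The group $\pi_1(P)$ is free of rank two. Denote by $\cQ$ the set of homogeneous quasimorphisms $\psi:\pi_1(P)\to\R$ of defect at most $1$ that vanish on the loops around the three ends of $P$. By a theorem of Brooks \cite{Brooks}, $\cQ$ spans an infinite-dimensional vector space. Theorem~\ref{thm:norm} is a consequence of the following statement.

\begin{thm}\label{thm:qm}
For every $\psi\in\cQ$ there is a homogeneous quasimorphism $r_\psi$ on $\Ham(P\times\CP^{n-1})$ with the following properties.
\begin{enumerate}
\item[(i)] $r_\psi$ vanishes on every autonomous diffeomorphism.
\item[(ii)] $|r_\psi(\varphi)-r_\psi(\varphi')|\leq d_H(\varphi,\varphi')$.
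\item[(iii)] For every $w\in\pi_1(P)$ there exists $\varphi_w\in\Ham(P\times B)$, independent of $\psi$, such that $r_\psi(\varphi_w)=\psi(w)$.
\end{enumerate}
\end{thm}

Polterovich \cite{Pol} obtained quasimorphisms on Hamiltonian groups by averaging $\psi$ over all trajectories, and Brandenbursky \cite{Br} used this with $\psi$ vanishing on simple curves. We do not average. Instead, we fill the ends of $P$ with large discs, and add to the action of each periodic orbit the value of $\psi$ on its homotopy class. This is compatible with Floer theory, because a Floer cylinder spends a definite amount of energy each time it crosses one of the discs, while each crossing changes $\psi$ by at most the defect. The idea of playing these two facts against each other is taken from the Strip Lemma of Polterovich and Shelukhin \cite{PS26}, who apply it to the diagonal in a symmetric product of $S^2$. The argument of Entov and Polterovich \cite{EP} then turns the deformed spectral invariants into a quasimorphism $\mu_\psi$, and we set $r_\psi:=\mu_\psi-\mu_0$.

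\subsection{A uniform bound on the boundary depth.}
The main difficulty is property (i), since in higher dimensions the orbits of an autonomous flow can represent any homotopy class. We show that orbits in complicated classes are nevertheless almost invisible to filtered Floer homology. Call a free homotopy class on a surface {\it non-simple} if it is not represented by an iterate of a simple closed curve; in particular, it is not trivial. The {\it boundary depth} $\beta_\alpha(H)$, recalled in Section~\ref{sec:prelim}, is the length of the longest bar of $H$ in the class $\alpha$.

\begin{thm}\label{thm:depth}
Let $\Sigma$ be a closed symplectic surface of genus at least two, let $\alpha$ be a non-simple class on $\Sigma$, and let $m\geq1$. Then, over the rational numbers,
\[
\beta_\alpha(F)\leq2
\]
for every autonomous Hamiltonian $F$ on $\Sigma\times\CP^m$.
\end{thm}

The proof goes through disjointly supported Hamiltonians. We show that two non-negative autonomous Hamiltonians with disjoint supports cannot both have long bars in a non-simple class, and then cut $F$ along its level sets.

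\subsection*{Organization of the paper.}
In Section~\ref{sec:prelim} we set up Floer theory and collect the results that we quote. Theorem~\ref{thm:depth} is proved in Section~\ref{sec:depth}. The quasimorphisms $\mu_\psi$ are constructed in Section~\ref{sec:deform} and compared with $\mu_0$ in Section~\ref{sec:compare}. In Section~\ref{sec:compute} we evaluate $r_\psi$ on examples and conclude the proofs of Theorems~\ref{thm:norm} and~\ref{thm:qm}.

\section{Preliminaries.}\label{sec:prelim}
We write $N:=\CP^m$, which is a point when $m=0$. Floer theory will be used only on the closed manifolds $Y=\Sigma\times N$ and $Y=S^2\times N$, and only with almost complex structures for which every non-constant holomorphic sphere has Chern number at least $2$. On $\Sigma\times N$ this is automatic; for $S^2\times N$ see Section~\ref{sec:deform}. The classical constructions of \cite{FHS,HS,PSS,MS} therefore apply. Signs are defined using orientation lines, as in \cite{Ab}.

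\subsection{Hamiltonian Floer homology.}
Let $\Lambda$ be the field of series $\sum a_iT^{\lambda_i}$ with $a_i\in\Q$ and real $\lambda_i\to\infty$. Let $\val$ denote the smallest exponent, and let $\Lambda_0:=\{\val\geq0\}$. Our sign convention is $\omega(X_H,\cdot)=dH$. For a non-degenerate $H:Y\times S^1\to\R$, let $CF(H)$ be the free $\Lambda_0$-module generated by the $1$-periodic orbits of $H$, without cappings.

A {\it Floer datum} on a Riemann surface $S$ with cylindrical ends consists of a $1$-form $K\in\Omega^1(S;C^\infty(Y))$ and a family $J$ of compatible almost complex structures. On each end the datum is translation-invariant and $K=H\,dt$. A solution of $(du-X_K)^{0,1}=0$ has energy $E(u)=\frac12\int_S|du-X_K|^2$. It is counted with the weight $\pm T^{\Etop(u)}$, where
\begin{equation}\label{eq:energy}
\Etop(u):=\int_Su^*\omega+\sum_{\text{outputs}}\int H\,dt-\sum_{\text{inputs}}\int H\,dt=E(u)+\int_SR_K(u)
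\end{equation}
and $R_K$ is the curvature of $K$. For a homotopy $H_s$ with the input at $s=-\infty$ we have $R_K=\partial_sH_s\,ds\wedge dt$. Put $\kappa(K):=\int_S\min_YR_K$. If $\kappa\geq-c$ throughout a family of data, then by (\ref{eq:energy}) the associated operations and chain homotopies, multiplied by $T^c$, are defined over $\Lambda_0$. In particular, the differential $\partial$ is defined over $\Lambda_0$, and so is the monotone continuation map $CF(H)\to CF(H')$ when $H\leq H'$.

The complex $CF(H)$ splits into summands $CF_\alpha(H)$ indexed by free homotopy classes. For $b>0$ we denote
\[
HF_\alpha(H):=H\big(CF_\alpha(H)\big),\qquad HF_\alpha(H;b):=H\big(CF_\alpha(H)\otimes\Lambda_0/T^b\big),
\]
and we omit the subscript of $HF$ for the contractible class. The PSS construction \cite{PSS} gives chain maps
\[
\iota_H:H^*(Y;\Lambda)\to CF(H)\otimes\Lambda,\qquad \pi_H:CF(H)\otimes\Lambda\to H^*(Y;\Lambda),
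\]
with $\pi_H\iota_H=\id$ and $\iota_H\pi_H$ homotopic to the identity. They are compatible with continuation maps and identify the quantum product $*$ with the pair-of-pants product. The map $\iota_H$ is defined over $\Lambda_0$ if $H>0$, and $\pi_H$ is defined over $\Lambda_0$ if $H<0$. Adding a constant $c$ to $H$ does not change the complex, and $\iota_{H+c}=T^c\iota_H$, $\pi_{H+c}=T^{-c}\pi_H$. Finally, for $\bar H(\cdot,t):=-H(\cdot,-t)$, the complex $CF(\bar H)$ is dual to $CF(H)$, and $\pi_{\bar H}$ is the transpose of $\iota_H$ with respect to the Poincar\'e pairing.

\subsection{Boundary depth.}
A finitely generated free complex over $\Lambda_0$ is a direct sum of copies of $\Lambda_0$ and of {\it elementary complexes} $x\mapsto T^\ell y$, see \cite{UZ}. When $\alpha$ is non-trivial, only elementary complexes occur in $CF_\alpha(H)$. The largest $\ell$ that occurs is the {\it boundary depth} $\beta_\alpha(H)$, see \cite{Usher}; it is zero if there are no orbits in the class $\alpha$. Equivalently, $\beta_\alpha(H)$ is the least $\ell$ such that $T^\ell\cdot HF_\alpha(H)=0$. Continuation maps give the stability inequality
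\[
|\beta_\alpha(H)-\beta_\alpha(H')|\leq\int_0^1\osc(H_t-H'_t)\,dt,\qquad \osc:=\max-\min,
\]
by which $\beta_\alpha$ extends to degenerate Hamiltonians. The following facts can be checked on each summand.
\begin{itemize}
\item If $b<\beta_\alpha(H)$, then $HF_\alpha(H;b)$ has a direct summand $\Lambda_0/T^b$.
\item If $\ell\geq\beta_\alpha(H)$, then $T^\ell\cdot\id$ is null-homotopic on $CF_\alpha(H)$.
\item The pairing $HF(H;b)\times HF(\bar H;b)\to\Lambda_0/T^b$ has no kernel on either side.
\end{itemize}

\subsection{The Mayer--Vietoris sequence.}
Let $F,G_1,G_2$ be autonomous Hamiltonians on $\Sigma\times N$, with $G_1,G_2\geq0$. We say that $(F;G_1,G_2)$ is {\it separated} if there are disjoint compact domains $W_1,W_2$ such that $G_i$ is supported in the interior of $W_i$, and $F$ is locally constant near $\partial W_1\cup\partial W_2$. The next lemma is a special case of a construction of Varolgunes \cite{Var}. We recall his argument in the form that we need.

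\begin{lemma}[Varolgunes]\label{lem:MV}
Let $(F;G_1,G_2)$ be separated and let $\delta>0$. There are non-degenerate Hamiltonians $H_{00}\leq H_{10},H_{01}\leq H_{11}$ with $|H_{ij}-(F+iG_1+jG_2)|<\delta$, whose continuation maps form a long exact sequence
\[
\cdots\to HF_\alpha(H_{00})\to HF_\alpha(H_{10})\oplus HF_\alpha(H_{01})\to HF_\alpha(H_{11})\to\cdots
\]
for every class $\alpha$. The same holds with coefficients in $\Lambda_0/T^b$.
\end{lemma}
\begin{proof}
Add to $F$ a $C^2$-small function without critical points in a collar of $\partial W_1\cup\partial W_2$. Add to $G_i$ a much smaller non-negative function that is positive exactly on the interior of $W_i$. After a generic perturbation away from the collar we obtain non-degenerate Hamiltonians $H_{ij}=H_{00}+iK_1+jK_2$, where $K_i\geq0$ is positive exactly on the interior of $W_i$. None of their $1$-periodic orbits meets $\partial W_1\cup\partial W_2$.

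Form the total complex of the square of monotone continuation maps, including the chain homotopy along its diagonal, and reduce it modulo the maximal ideal of $\Lambda_0$. Only solutions with $\Etop=0$ survive. They are trivial cylinders over orbits near which the input and output Hamiltonians coincide, and by parity they do not contribute to the diagonal homotopy. The reduced complex is therefore a direct sum of squares of isomorphisms, for orbits outside $W_1\cup W_2$, and of single isomorphisms, for orbits inside $W_1$ or $W_2$. It is acyclic. Hence the total complex is a sum of elementary complexes with $\ell=0$, and is contractible.
\end{proof}

For a non-trivial class $\alpha$, the torsion exponent of each of the three terms of the sequence is at most the sum of the other two. Letting $\delta\to0$ gives:

\begin{cor}\label{cor:MV}
If $(F;G_1,G_2)$ is separated and $\alpha$ is non-trivial, then each of the numbers
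\[
\beta_\alpha(F),\qquad\max\{\beta_\alpha(F+G_1),\beta_\alpha(F+G_2)\},\qquad\beta_\alpha(F+G_1+G_2)
\]
is at most the sum of the other two. In particular, non-negative autonomous Hamiltonians with pairwise disjoint supports satisfy
\begin{equation}\label{eq:max}
\beta_\alpha(G_1+\cdots+G_k)=\max_i\beta_\alpha(G_i).
\end{equation}
\end{cor}

\subsection{Quasimorphisms and curves on surfaces.}
A function $\psi$ on a group is a {\it quasimorphism} if its {\it defect}, $\sup|\psi(gg')-\psi(g)-\psi(g')|$, is finite. It is {\it homogeneous} if $\psi(g^k)=k\psi(g)$ for all $k\in\Z$. Every quasimorphism lies at a bounded distance from its homogenization $\lim\psi(g^k)/k$. Homogeneous quasimorphisms are invariant under conjugation and additive on commuting elements. See \cite{Cal}.

We use Scott's theorem \cite{Scott}: if $\Sigma$ is a closed hyperbolic surface, $\Gamma\subset\pi_1(\Sigma)$ is finitely generated and $C\subset\HH^2/\Gamma$ is compact, then $C$ embeds in an intermediate cover that is finite over $\Sigma$. Suppose that $\alpha$ is non-simple, and write $\alpha=\alpha_0^k$ with $\alpha_0$ primitive and $k\geq1$. Two lifts to $\HH^2$ of the geodesic representing $\alpha_0$ cross each other. High powers of the deck translations along these lifts generate a Schottky group $\Gamma$, and in $\HH^2/\Gamma$ the lifts project to simple closed geodesics that meet once. Scott's theorem yields the following.

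\begin{lemma}\label{lem:Scott}
There exist a finite cover $\Sigma'\to\Sigma$ and simple closed geodesics $\gamma_1,\gamma_2\subset\Sigma'$, both covering $\alpha_0$, that meet transversely at exactly one point.
\end{lemma}

\section{Bounding the boundary depth.}\label{sec:depth}
In this section $m\geq1$ and $X:=\Sigma\times N$. We fix a non-simple class $\alpha=\alpha_0^k$, together with $\Sigma',\gamma_1,\gamma_2$ as in Lemma~\ref{lem:Scott}. Put $X':=\Sigma'\times N$. A Hamiltonian on $X$ and its pullback to $X'$ are denoted by the same letter. Floer homology in the class $\alpha$ is taken on $X$, whereas Floer homology in the contractible class is taken on $X'$. The latter is graded modulo $2m+2$, and the degree one part of $H^*(X')$ in this grading is $H^1(\Sigma')$.

\subsection{A simpler case: disjointly supported Hamiltonians.}
Our goal here is the following statement.

\begin{prop}\label{pro:disjoint}
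If $F_1,F_2\geq0$ are autonomous Hamiltonians on $X$ with disjoint supports, then $\min\{\beta_\alpha(F_1),\beta_\alpha(F_2)\}\leq1$.
\end{prop}

We start with a lemma which says, roughly, that a cohomology class supported away from $F$ vanishes on the long bars of $F$. It is based on the familiar fact that the Floer-theoretic bracket with a class in $H^1$ multiplies each orbit by the period of that class. For the bracket, see for example \cite{Ab,SS}.

\begin{lemma}\label{lem:bracket}
Let $F\geq0$ be an autonomous Hamiltonian on $X$ and let $0<b<\beta_\alpha(F)$. Let $G<-F$ be a non-degenerate Hamiltonian on $X'$. If $\theta\in H^1(\Sigma';\Lambda_0/T^b)$ is of the form $\pi_G(x)$ with $x\in HF^1(G;b)$, then $\theta(\gamma_1)=\theta(\gamma_2)=0$.
\end{lemma}
\begin{proof}
Let $\gamma$ be one of the $\gamma_i$, and take any $\delta>0$ such that $G<-F-2\delta$. Choose non-degenerate Hamiltonians $H_{-1},H_0,H_1$ on $X$ that are $C^\infty$-small perturbations of
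\[
-F-\delta,\qquad-\delta/2,\qquad F,
\]
respectively. When the perturbations are small enough, $G<H_{-1}<H_0<H_1$, $-\delta<H_0<0$, $\beta_\alpha(H_1)>b$ and $CF_\alpha(H_0)=0$. Denote by $x_{-1}$ and $x_0$ the images of $x$ in $HF(H_{-1};b)$ and $HF(H_0;b)$.

\medskip
\noindent\underline{Step 1:} We define operations
\[
\mathcal B_{ij}:HF(H_i;b)\otimes HF_\alpha(H_1;b)\to HF_\alpha(H_j;b),\qquad(i,j)\in\{(-1,0),(-1,1),(0,1)\}.
\]
For $\tau\in S^1$ let $S_\tau:=(\R\times S^1)\setminus\{(0,\tau)\}$, with inputs at $(0,\tau)$ and at $s=-\infty$, and with the output at $s=+\infty$. Since $j\geq i+1$, there is a $1$-form $\sigma_0$ on $S_0$ with $d\sigma_0\geq0$ that equals $i\,dt$, $dt$ and $j\,dt$ on these three ends. Translating the form and the cylindrical coordinates gives $\sigma_\tau$ on $S_\tau$. We use Floer data
\begin{equation}\label{eq:data}
K_\tau=F\,\sigma_\tau+(\text{a real $1$-form on }S_\tau)+(\text{a small term}),
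\end{equation}
equal to $H_i\,dt$, $H_1\,dt$ and $H_j\,dt$ on the ends. The first term has curvature $F\,d\sigma_\tau\geq0$; this is where we use that $F$ is autonomous. The second term accounts for the additive constants and contributes at least $\delta/2$ to $\kappa$. Hence $\kappa(K_\tau)\geq0$ when the perturbations are small.

Let $\Sigma_\alpha:=\HH^2/\langle\alpha_0\rangle$. Let $p:\Sigma_\gamma\to\Sigma_\alpha$ be the finite cover of this annulus whose core is $\gamma$, and let $q:\Sigma_\gamma\to\Sigma'$ be the covering map. A contractible orbit $x'$ in $X'$ determines a locally finite sum $p_*q^*x'$ of orbits in $\Sigma_\alpha\times N$. The assignment $p_*q^*$ commutes with differentials, continuation maps and the maps $\iota$, since these count null-homotopic curves. An orbit $y$ in the class $\alpha$ has a unique closed lift to $\Sigma_\alpha\times N$. We define $\mathcal B_{ij}(x',y)$ by counting rigid pairs $(\tau,u)$, where $u:S_\tau\to\Sigma_\alpha\times N$ is a solution with inputs $p_*q^*x'$ and the lift of $y$. Such a solution is determined by its projection to the closed manifold $X$, so compactness holds as usual. Since $\tau$ ranges over a closed manifold, the count is a chain map.

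\medskip
\noindent\underline{Step 2:} We claim that $\mathcal B_{01}(x_0,\cdot)=0$. The continuation maps $H_{-1}\to H_0$ and $H_0\to H_1$ can also be defined by data of the form (\ref{eq:data}). Gluing the first to the punctured input of $\mathcal B_{01}$, or the second to the output of $\mathcal B_{-1,0}$, produces data of type $(-1,1)$. The conditions on $\sigma$ are convex, so these two families are homotopic through data with $\kappa\geq0$. Thus, for every $y\in HF_\alpha(H_1;b)$, the class $\mathcal B_{01}(x_0,y)=\mathcal B_{-1,1}(x_{-1},y)$ is the continuation image of $\mathcal B_{-1,0}(x_{-1},y)$. The latter lies in $HF_\alpha(H_0;b)=0$.

\medskip
\noindent\underline{Step 3:} We compute the same operation in another way. As $-\delta<H_0<0$, the map $T^\delta\iota_{H_0}$ and the homotopy between $T^\delta\iota_{H_0}\pi_{H_0}$ and $T^\delta\id$ are defined over $\Lambda_0$. Hence $T^\delta x_0=(T^\delta\iota_{H_0})(\theta)$.

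Let $Z\subset\Sigma'$ be a generic $1$-cycle Poincar\'e dual to $\theta$, and glue the discs defining $\iota_{H_0}$ into the puncture. The resulting operation counts pairs $(\tau,u)$, where $u$ is a solution on the whole cylinder and $u(0,\tau)\in(p_*q^*Z)\times N$. Up to a real $1$-form, the glued data are small perturbations of $H_1\,dt$. We may therefore deform them, keeping $\kappa\geq-\delta$, to a regular translation-invariant datum. The parameter $\tau$ and the incidence condition cancel in the dimension count, so rigid pairs consist of Floer cylinders of index zero. These are the trivial cylinders. Thus each orbit is multiplied by its intersection number with $(p_*q^*Z)\times N$, which is $k\,\theta(\gamma)$. We obtain
\[
0=T^\delta\mathcal B_{01}(x_0,y)=\pm\,T^\delta k\,\theta(\gamma)\,y\qquad\text{for all }y\in HF_\alpha(H_1;b).
\]
This module has a summand $\Lambda_0/T^b$ and $k$ is invertible, so $T^\delta\theta(\gamma)=0$. Since $\delta$ is arbitrarily small, $\theta(\gamma)=0$.
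\end{proof}

Let $\theta_1\in H^1(\Sigma';\Q)$ be Poincar\'e dual to $\gamma_1$. The next lemma is the step that uses the quantum cohomology of $\CP^m$.

\begin{lemma}\label{lem:dual}
Let $F\geq0$ be an autonomous Hamiltonian on $X$ and let $0<b<\beta_\alpha(F)$. Then $\iota_H(T\theta_1)=0$ in $HF(H;b)$, for every non-degenerate $H>F$ on $X'$.
\end{lemma}
\begin{proof}
Let $h\in H^2(N)$ be the hyperplane class and put $a:=\theta_1\smile h^m$. The Poincar\'e pairing of $a$ with $\theta\in H^1(\Sigma')$ is $\pm\theta(\gamma_1)$. By Lemma~\ref{lem:bracket}, applied to $G=\bar H<-F$, the class $\iota_H(a)$ pairs trivially with $HF(\bar H;b)$. Hence $\iota_H(a)=0$ in $HF(H;b)$. Since $H>0$, the map $\iota_H$ intertwines the quantum product by $h$ with the cap product by $h$, up to a homotopy defined over $\Lambda_0$. It remains to notice that $h*a=T\theta_1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:disjoint}]
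Suppose that $\beta_\alpha(F_1),\beta_\alpha(F_2)>b>1$, and choose $\delta>0$ with $1+2\delta<b$. Apply Lemma~\ref{lem:MV} on $X'$ to the separated triple $(-F_2;F_1,F_2)$. The Hamiltonians $H_{00}$, $H_{01}$ and $H_{11}$ are then $\delta$-close to $-F_2$, $0$ and $F_1$. Consider the class
\[
x_{01}:=\iota_{H_{01}+\delta}(T\theta_1)\in HF^1(H_{01};b).
\]
Its image in $HF(H_{11};b)$ is $\iota_{H_{11}+\delta}(T\theta_1)$, which vanishes by Lemma~\ref{lem:dual}. By exactness, $x_{01}$ is the image of some $x\in HF^1(H_{00};b)$. For $G:=H_{00}-\delta<-F_2$ we find
\[
\pi_G(x)=\pi_{H_{01}-\delta}(x_{01})=T^{1+2\delta}\theta_1.
\]
Lemma~\ref{lem:bracket}, applied to $F_2$, gives $T^{1+2\delta}\theta_1(\gamma_2)=0$ in $\Lambda_0/T^b$. This is impossible, since $\theta_1(\gamma_2)=\pm1$.
\end{proof}

\subsection{General autonomous Hamiltonians.}
\begin{proof}[Proof of Theorem~\ref{thm:depth}]
Adding a constant, we may assume that $F\geq1$. For a smooth $f:\R\to\R$ abbreviate $\beta(f):=\beta_\alpha(f\circ F)$. By Sard's theorem, Corollary~\ref{cor:MV} applies to $(f\circ F;g_1\circ F,g_2\circ F)$ whenever the supports of $g_1,g_2\geq0$ are separated by open intervals on which $f$ is constant.

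\medskip
\noindent\underline{Step 1:} There exist $t_0\in\R$ and $\varepsilon_0>0$ such that $\beta(g)\leq1$ for every $g\geq0$ that vanishes near $t_0$ and is supported in an interval shorter than $\varepsilon_0$. Indeed, suppose that there are functions $g_j\geq0$ with $\beta(g_j)>1$ whose supports have diameters tending to zero; otherwise any $t_0$ will do. These supports meet the compact image of $F$, so a subsequence of them converges to a point $t_0$. If $g\geq0$ vanishes near $t_0$, its support is disjoint from that of some $g_j$, and Proposition~\ref{pro:disjoint} gives $\beta(g)\leq1$.

\medskip
\noindent\underline{Step 2:} Suppose that $g\geq0$ is supported in an interval shorter than $\varepsilon_0$ and is constant on an open interval $I\ni t_0$. We claim that
\begin{equation}\label{eq:step2}
\beta(g)\leq1+\max g-g(t_0).
\end{equation}
Take cutoff functions $\chi,\chi':\R\to[0,1]$ supported in $I$, with $\chi=1$ near $t_0$ and $\chi'=1$ near $\supp\chi$. Put $g_1:=\chi g$ and $g_2:=(1-\chi')(\max g-g)$. Corollary~\ref{cor:MV} for the triple $(g-g_1;g_1,g_2)$ gives
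\[
\beta(g)\leq\beta(g-g_1)+\beta(g+g_2).
\]
The first term is at most $1$ by Step 1. The second is at most $\osc(g+g_2)=\max g-g(t_0)$, by stability.

\medskip
\noindent\underline{Step 3:} Let $0<\varepsilon<\min\{1,\varepsilon_0/2\}$ and $t_j:=t_0+j\varepsilon$, $j\in\Z$. Choose a smooth non-decreasing function $f$ that equals $\max\{t_j,0\}$ on a small interval $I_j$ around each $t_j$. Choose cutoff functions $\chi_j:\R\to[0,1]$ supported in $I_j$ and equal to $1$ near $t_j$, and put
\[
g_1:=\sum_{j\text{ even}}\chi_jf,\qquad g_2:=\sum_{j\text{ odd}}\chi_jf.
\]
Each of $f-g_1-g_2$, $f-g_1$ and $f-g_2$ is a sum of non-negative functions with disjoint supports, each lying in an interval of length $2\varepsilon$. Only finitely many of these supports meet the image of $F$. All the summands vanish near $t_0$, except possibly for one summand of $f-g_2$, for which (\ref{eq:step2}) gives the bound $1+\varepsilon$. By Corollary~\ref{cor:MV}, Step 1 and (\ref{eq:max}),
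\[
\beta(f)\leq\beta(f-g_1-g_2)+\max\{\beta(f-g_1),\beta(f-g_2)\}\leq2+\varepsilon.
\]
Since $|f\circ F-F|\leq\varepsilon$, we conclude that $\beta_\alpha(F)\leq2+3\varepsilon$, and let $\varepsilon\to0$.
\end{proof}

\section{Deforming the spectral invariants.}\label{sec:deform}
From now on $m\geq0$ is arbitrary and $\psi\in\cQ$. By the non-compact version of Moser's theorem \cite{GS}, we may identify $P$ with the complement of three disjoint closed discs $D_1,D_2,D_3$ in a symplectic sphere $S^2$, where each $D_i$ has a symplectic coordinate $z\in\C$, $|z|\leq30$. We call these discs {\it holes}, and write $D_i(\rho):=\{|z|\leq\rho\}\subset D_i$. The total area of the holes is $2700\pi<10^4$. Hence, denoting by $A$ the area of the sphere,
\begin{equation}\label{eq:half}
\operatorname{area}(P)>A/2.
\end{equation}
Put $M:=S^2\times N$ and $U:=P\times N$.

Let $J_0$ be a product complex structure on $M$ that is standard in the coordinates $z$. We only use compatible almost complex structures in a small contractible $C^0$-neighborhood of $J_0$. For these, every non-constant holomorphic sphere has Chern number at least $2$. Indeed, for a fixed small $\epsilon>0$ we may assume that they are tamed by the product forms with periods $(1,\epsilon)$ and $(\epsilon,1)$. The bidegree $(d_1,d_2)$ of a sphere then satisfies $d_1+\epsilon d_2>0$ and $\epsilon d_1+d_2>0$, and this forces $2d_1+(m+1)d_2\geq2$.

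\subsection{Admissible data.}
\begin{defin}
A function on $M$ is {\it split} if its restriction to each $D_i\times N$ is the sum of a linear function of $z$, the same for all $i$, and a function on $N$. The $z$-component of its Hamiltonian vector field over the holes is then a constant $v\in\C$, which we call the {\it slope}. A Hamiltonian $H$ is {\it admissible} if it is non-degenerate and all $H_t$ are split, with a time-independent slope satisfying $0<|v|\leq1$. A Floer datum is {\it admissible} if $K$ takes values in split functions, its ends are admissible Hamiltonians, and over the holes $J$ is the product of the standard structure with a structure on $N$.
\end{defin}

For an admissible $H$ and a loop $x$ in $M$, put $L(x):=\|\dot x-X_H(x)\|_{L^2}$. Suppose that $x$ meets $D_i(20)\times N$. Integrating $\dot z-v$ over the whole loop, or over an arc crossing $\{20\leq|z|\leq30\}$, gives
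\begin{equation}\label{eq:loops}
L(x)\geq|v|\ \text{ if }x\subset D_i\times N,\qquad L(x)\geq9\ \text{ otherwise}.
\end{equation}
The first inequality holds for every loop in $D_i\times N$. Thus every $1$-periodic orbit $x$ of $H$ avoids the sets $D_i(20)\times N$. It determines a conjugacy class in $\pi_1(P)$, and so a number $\psi(x)$. Moreover, every orbit meets $U$. It follows that non-degeneracy and regularity can be achieved by perturbations supported in $U$. In particular, every Hamiltonian that is compactly supported in $U$ is a $C^\infty$-limit of admissible ones.

For an admissible datum on $S$, the slopes of $K$ form a $1$-form $\xi\in\Omega^1(S;\C)$. Let $\|\xi\|^2$ be the integral of $|\xi|^2$ over the compact part of $S$, outside of which the datum is translation-invariant. For the Floer differential this part is empty and $\|\xi\|=0$.

\begin{lemma}\label{lem:crossing}
Let $u:S\to M$ be a solution for an admissible datum, where $S$ has genus zero, one output $y$ and inputs $x_1,\dots,x_k$, $k\in\{1,2\}$. There are points $p_i\in D_i(10)$ such that $u$ is transverse to $\bigcup_i\{p_i\}\times N$ and meets it at most
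\begin{equation}\label{eq:crossings}
\frac{2E(u)+\|\xi\|^2}{100\pi}
\end{equation}
times. Consequently,
\begin{equation}\label{eq:jump}
\Big|\psi(y)-\sum_j\psi(x_j)\Big|\leq\tfrac12E(u)+\|\xi\|^2+k-1.
\end{equation}
\end{lemma}
\begin{proof}
Let $z$ denote the horizontal component of $u$ on the preimage of $\bigcup_iD_i(10)\times N$. On the compact part of $S$,
\[
|\det dz|\leq\tfrac12|dz|^2\leq|dz-\xi|^2+|\xi|^2.
\]
On an end we have $\partial_tz=v+i\partial_sz$, so $|\det dz|\leq|\partial_sz|^2+|v|\,|\partial_sz|$. If the loop $u(s,\cdot)$ meets some $D_i(10)\times N$, then $|v|\leq L(u(s,\cdot))$ by (\ref{eq:loops}). The integral of $|\det dz|$ along this loop is therefore at most $2L(u(s,\cdot))^2$, whereas the energy on the end is $\int L^2\,ds$. Altogether $\int|\det dz|\leq2E(u)+\|\xi\|^2$. Each $D_i(10)$ has area $100\pi$, so the area formula and Sard's theorem provide the points $p_i$.

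Let $r$ be the number of intersections. Removing small discs around them from $S$, we see that the class of $y$ in $\pi_1(S^2\setminus\{p_1,p_2,p_3\})\cong\pi_1(P)$ is a product of conjugates of the $x_j$ and of $r$ conjugates of loops around the punctures or their inverses. Since $\psi$ vanishes on the latter and has defect at most $1$, the left-hand side of (\ref{eq:jump}) is at most $r+k-1$.
\end{proof}

\subsection{The quasimorphisms $\mu_\psi$.}
For an admissible $H$ define a valuation on $CF(H)\otimes\Lambda$ by
\[
\nu_\psi\Big(\sum\lambda_x\,x\Big):=\min_x\big(\val\lambda_x+\psi(x)\big).
\]
For $0\neq a\in H^*(M;\Lambda)$ put
\[
c_\psi(a,H):=\sup\{\nu_\psi(\zeta):\ \zeta\in\iota_H(a)+\operatorname{Im}\partial\}.
\]
This number is finite, because subspaces of a finite-dimensional space over $\Lambda$ are closed. For $\psi=0$ it is the usual spectral invariant, in the convention in which $c_0(1,H)=\min H$ for a $C^2$-small Morse function $H$.

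By (\ref{eq:energy}) and (\ref{eq:jump}), the operation $\Phi$ defined by an admissible datum with $k$ inputs satisfies
\begin{equation}\label{eq:filtered}
\nu_\psi\big(\Phi(\zeta_1,\dots,\zeta_k)\big)\geq\sum_j\nu_\psi(\zeta_j)+\kappa(K)-\|\xi\|^2-(k-1).
\end{equation}
For a linear homotopy between admissible Hamiltonians with slopes $v,v'$, taking place over $s\in[0,1]$, this gives
\begin{equation}\label{eq:cont}
c_\psi(a,H')\geq c_\psi(a,H)+\int_0^1\min(H'_t-H_t)\,dt-\max\{|v|^2,|v'|^2\}.
\end{equation}
Let $F$ be compactly supported in $U$. If admissible Hamiltonians $H$ converge uniformly to $F$, their slopes tend to zero. By (\ref{eq:cont}), the numbers $c_\psi(a,H)$ converge, uniformly in $a$, to a limit $c_\psi(a,F)$.

\begin{prop}\label{pro:properties}
The number $c_\psi(a,F)$ depends on $F$ only through the element $\varphi$ of the universal cover $\widetilde{\Ham}(U)$ that $F$ generates. It has the following properties.
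\begin{itemize}
\item (stability) $\int_0^1\min(F_t-G_t)\,dt\leq c_\psi(a,F)-c_\psi(a,G)\leq\int_0^1\max(F_t-G_t)\,dt$.
\item (triangle inequality) $c_\psi(a*a',\varphi\varphi')\geq c_\psi(a,\varphi)+c_\psi(a',\varphi')-1$, whenever $a*a'\neq0$.
\item (duality) $-c_\psi(a,\varphi)=\sup\{c_\psi(a',\varphi^{-1}):\langle a,a'\rangle=1\}$.
\end{itemize}
\end{prop}
\begin{proof}
Stability follows from (\ref{eq:cont}). If $F_1$ and $F_2$ generate the same element, a homotopy between their flows gives a form $K_0$ on the cylinder with ends $F_1,F_2$, values in $C_c^\infty(U)$ and zero curvature. Likewise, if $F_1,F_2,F_3$ generate $\varphi,\varphi',\varphi\varphi'$, there is such a flat form on the pair of pants; see \cite[Chapter 12]{MS}. Choose admissible $H_j$ close to $F_j$, and add to $K_0$ the forms $(H_j-F_j)\,dt$, cut off on the respective ends. The resulting datum is admissible, and $\kappa(K)\to0$, $\|\xi\|\to0$ as $H_j\to F_j$ in $C^\infty$. Invariance and the triangle inequality now follow from (\ref{eq:filtered}).

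If $H$ is admissible then so is $\bar H$, and reversing an orbit changes the sign of $\psi$. The valuations $\nu_\psi$ on $CF(H)\otimes\Lambda$ and $CF(\bar H)\otimes\Lambda$ are therefore dual to each other. In a finite-dimensional valued space with an orthogonal basis, every subspace has an orthogonal complement \cite{UZ}. Hence the induced valuations on homology are dual as well. This is the duality formula for $H$, and it passes to the limit because the convergence is uniform in $a'$.
\end{proof}

Let $\eta\in H^2(S^2)$ be the class of a point. The quantum cohomology of $M$ is $\Lambda[\eta,h]/(\eta^2-T^A,h^{m+1}-T)$. Put
\[
e_S:=\tfrac12(1+T^{-A/2}\eta),\qquad e_N:=\tfrac1{m+1}\sum_{j=0}^m\big(T^{-1/(m+1)}h\big)^j,\qquad e:=e_S\otimes e_N.
\]
Then $e*e=e$ and $e*H^*(M;\Lambda)=\Lambda e$.

\begin{cor}\label{cor:qm}
The function $c_\psi(e,\cdot)$ is a quasimorphism on $\widetilde{\Ham}(U)$.
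\end{cor}
\begin{proof}
This is the argument of \cite{EP}. If $\langle e,a'\rangle=1$, then $e*a'=\lambda e$ with $\lambda=\langle e,1\rangle^{-1}$. By the triangle inequality,
\[
c_\psi(e,\varphi^{-1})+\val\lambda\geq c_\psi(e,\id)+c_\psi(a',\varphi^{-1})-1.
\]
Taking the supremum over $a'$ gives $c_\psi(e,\varphi^{-1})\geq-c_\psi(e,\varphi)-C$, with $C$ independent of $\varphi$. Applying the triangle inequality to $\varphi\cdot\varphi'$ and to $(\varphi\varphi')\cdot\varphi'^{-1}$, we get
\[
-1\leq c_\psi(e,\varphi\varphi')-c_\psi(e,\varphi)-c_\psi(e,\varphi')\leq C+1.\qedhere
\]
\end{proof}

We denote by $\mu_\psi$ the homogenization of $c_\psi(e,\cdot)$, and set $r_\psi:=\mu_\psi-\mu_0$. Stability survives homogenization, so both $\mu_\psi(F)-\mu_\psi(G)$ and $\mu_0(F)-\mu_0(G)$ lie between $\int\min(F_t-G_t)\,dt$ and $\int\max(F_t-G_t)\,dt$. Therefore
\begin{equation}\label{eq:Lipschitz}
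|r_\psi(F)-r_\psi(G)|\leq\int_0^1\osc(F_t-G_t)\,dt.
\end{equation}

\section{Comparing the two filtrations.}\label{sec:compare}
Let $\Sigma$ be the closed surface of genus three obtained from $S^2$ by replacing each $D_i(10)$ with a one-holed torus, with any extension of the area form. As before, $X:=\Sigma\times N$. A Hamiltonian that is compactly supported in $U$ extends by zero both to $M$ and to $X$.

Suppose that $\alpha$ is a conjugacy class in $\pi_1(P)$ with $\psi(\alpha)\neq0$. Then $\alpha$ is neither trivial nor a power of a loop around an end. For a hyperbolic metric on $\Sigma$ in which the pair of pants $P$ has geodesic boundary, the geodesic representing $\alpha$ lies in $P$ and has a transverse self-intersection. Thus $\alpha$ is non-simple in $\Sigma$, it cannot be homotoped into $\Sigma\setminus P$, and no other conjugacy class of $\pi_1(P)$ becomes equal to it in $\Sigma$.

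\begin{prop}\label{pro:compare}
Let $F$ be a Hamiltonian that is compactly supported in $U$. Assume that, on $X$, $\beta_\alpha(F)\leq2$ for every $\alpha$ with $\psi(\alpha)\neq0$. Then $c_\psi(a,F)=c_0(a,F)$ for every $a$.
\end{prop}

Let $H$ be an admissible Hamiltonian uniformly close to $F$. Restrict it to the common part of $M$ and $X$, and extend it to a Hamiltonian $H_X$ on $X$ that is still close to $F$. By stability we may assume that $\beta_\alpha(H_X)\leq3$ whenever $\psi(\alpha)\neq0$. By the second inequality in (\ref{eq:loops}), which holds on $X$ as well, $H$ and $H_X$ have the same orbits in such a class $\alpha$. Choose almost complex structures on $M$ and $X$ that agree on the common part, are admissible on $M$, and are generic in $U$, so that both differentials are defined.

\begin{lemma}\label{lem:confine}
A Floer cylinder of $H$ with energy less than $10$ connects orbits in the same conjugacy class of $\pi_1(P)$. If $\psi(\alpha)\neq0$, then $H$ and $H_X$ have the same Floer cylinders of energy less than $10$ between orbits in the class $\alpha$.
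\end{lemma}
\begin{proof}
For such a cylinder in $M$, the number (\ref{eq:crossings}) is less than $1$. The cylinder thus avoids $\bigcup_i\{p_i\}\times N$, which proves the first assertion.

Now let $u$ be a cylinder of energy less than $10$ in the class $\alpha$, either in $M$ or in $X$. It is enough to show that $u$ does not meet the hypersurfaces $\{|z|=15\}$. Every loop $u(s,\cdot)$ meets $U$, since $\alpha$ cannot be represented in $D_i\setminus\{p_i\}$ or in $\Sigma\setminus P$. Suppose that $z_0:=z(u(s_0,t_0))$ has modulus $15$. There are $s_-\in(s_0-1,s_0)$ and $s_+\in(s_0,s_0+1)$ with $L(u(s_\pm,\cdot))^2<10$. By (\ref{eq:loops}), these two loops avoid $\{10\leq|z|\leq20\}$.

Let $O\subset(s_-,s_+)\times S^1$ be the relatively compact open set on which $|z-z_0|<5$. The function $\tilde z:=z-iv(s-s_0)$ is holomorphic on $O$, takes the value $z_0$, and satisfies $|\tilde z-z_0|\geq4$ on $\partial O$. Its image therefore contains a disc of radius $4$, and
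\[
16\pi\leq\int_O|\partial_s\tilde z|^2\leq2\int_O|\partial_sz|^2+2|v|^2(s_+-s_-)\leq24,
\]
a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:compare}]
Write the differential of $CF(H)\otimes\Lambda$ as $\partial=\partial'+\partial''$, where $\partial'$ counts cylinders of energy less than $10$. By (\ref{eq:jump}), $\partial''$ raises each of $\nu_0$ and $\nu_\psi$ by at least $5$. By Lemma~\ref{lem:confine}, $\partial'$ preserves the splitting by conjugacy classes. On a class $\alpha$ with $\psi(\alpha)\neq0$ it agrees modulo $T^{10}$ with the differential $\partial_X$ of $CF_\alpha(H_X)$. The signs agree too, since they are determined by the linearized operators.

For such $\alpha$ we have $\beta_\alpha(H_X)\leq3$, so there is an operator $Q_\alpha$ with $\partial_XQ_\alpha+Q_\alpha\partial_X=\id$ and with $T^3Q_\alpha$ defined over $\Lambda_0$. Let $Q$ be the direct sum of the $Q_\alpha$, extended by zero to the classes on which $\psi$ vanishes. It preserves classes, so it lowers each of $\nu_0$ and $\nu_\psi$ by at most $3$. Let $\Pi$ be the projection onto the span of the orbits with $\psi(x)=0$. Then
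\[
\Phi:=\id-\partial Q-Q\partial=\Pi+\Theta,
\]
where $\Theta$ raises each of the two valuations by at least $2$.

Let $\zeta$ be a cycle with $\nu_\psi(\zeta)\geq c$. The cycles $\zeta_j:=\Phi^j\zeta$ are homologous to $\zeta$ and satisfy $\nu_\psi(\zeta_j)\geq c$. The two valuations coincide on the image of $\Pi$, and hence
\[
\nu_0(\zeta_{j+1})\geq\min\{c,\ \nu_0(\zeta_j)+2\}.
\]
Thus $\nu_0(\zeta_j)\geq c$ for large $j$, which shows that $c_0(a,H)\geq c_\psi(a,H)$. Exchanging the roles of the valuations gives the opposite inequality. Finally, let $H\to F$.
\end{proof}

For $i\neq j$, denote by $W_{ij}\subset N$ the set where the homogeneous coordinates satisfy $|z_i|>|z_j|$.

\begin{cor}\label{cor:vanishing}
We have $c_\psi(a,F)=c_0(a,F)$ and $r_\psi(F)=0$ in each of the following cases.
\begin{enumerate}
\item[(a)] $F$ generates a loop, or $F$ is supported in $\Delta\times N$ for a disc $\Delta\subset P$.
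\item[(b)] $m\geq1$ and $F$ is autonomous.
\item[(c)] $m\geq1$ and $F$ is supported in $P\times W_{ij}$.
\end{enumerate}
In particular, $r_\psi$ descends to a homogeneous quasimorphism on $\Ham(U)$.
\end{cor}
\begin{proof}
Each case is closed under iteration, so it suffices to verify the assumption of Proposition~\ref{pro:compare}. In case (a) all orbits in $X$ are contractible; for a loop, this is because $X$ is connected and some points do not move. Case (b) is Theorem~\ref{thm:depth}.

For (c), the transposition of $z_i$ and $z_j$ displaces $W_{ij}$. It is a unitary reflection, and so it is generated by a Hamiltonian on $N$ of oscillation $1/2$. Concatenate $F$, reparametrized in time, with this Hamiltonian. A fixed point of the composition lies outside $\Sigma\times W_{ij}$, so its orbit projects to a point of $\Sigma$. The concatenation thus has $\beta_\alpha=0$, and by stability the reparametrized $F$ has $\beta_\alpha\leq1/2$.

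The last assertion holds because $\pi_1(\Ham(U))$ is central in $\widetilde{\Ham}(U)$.
\end{proof}

\section{Computing $r_\psi$ in special cases.}\label{sec:compute}
To distinguish the case $m=0$, we write $r^0_\psi$ for the quasimorphism on $\Ham(P)$.

\subsection{Pushing a large disc.}
By (\ref{eq:half}) there is a closed disc $\Delta\subset P$ of area greater than $A/2$. For $w\in\pi_1(P)$, a {\it push along $w$} is a compactly supported Hamiltonian isotopy $f_t$ of $P$ such that $f_1=\id$ on $\Delta$ and the points of $\Delta$ travel along loops in the class $w$. Such maps were studied in Hofer geometry by Khanevsky \cite{Kh}.

A push exists for every $w$. Indeed, a smooth isotopy with these properties is obtained by shrinking $\Delta$, moving it along $w$ and expanding it again. Moser's argument on the connected surface $P\setminus\Delta$ continues it, without moving $\Delta$, to an area-preserving map. The resulting path is homotopic with fixed ends to an area-preserving one, since the space of area forms is convex. Its flux can be cancelled by rotations supported near the ends of $P$.

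\begin{claim}\label{clm:push}
If $f$ is the time-one map of a push along $w$, then $r^0_\psi(f)=\psi(w)$.
\end{claim}
\begin{proof}
On $S^2$ the Floer complex is graded modulo $4$, and $1$ is the degree zero part of $2e_S$. Hence $c_\psi(1,\cdot)\geq c_\psi(e_S,\cdot)$. The triangle inequality gives the opposite inequality up to a constant. Thus $c_\psi(1,\cdot)-c_0(1,\cdot)$ lies at a bounded distance from $r^0_\psi$.

Let $H$ be admissible. For an orbit $x$ of degree zero modulo $4$, let $\mathcal A(x)$ be the topological energy of the capping disc for which the degree of $x$ is exactly zero. By monotonicity, in the basis $T^{\mathcal A(x)}x$ the degree zero part of $\iota_H(1)+\operatorname{Im}\partial$ is an affine subspace defined over $\Q$. Replacing the coefficients of one of its elements by their constant terms gives another element, whose valuation $\nu_\psi$ is not smaller. Therefore
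\begin{equation}\label{eq:rational}
c_\psi(1,H)=\max_\zeta\ \min_{x\in\supp\zeta}\big(\mathcal A(x)+\psi(x)\big),
\end{equation}
where $\zeta$ runs over the rational points of this subspace.

Let $F$ generate the push. Let $G$ be an autonomous Hamiltonian that is supported in the interior of $\Delta$ and equals $1$ on a disc of area greater than $A/2$. Then $G-1$ is supported in a disc that is displaceable in $S^2$. By the energy-capacity inequality \cite{EP,MS} and Corollary~\ref{cor:vanishing}(a), $c_\psi(1,\lambda G)=c_0(1,\lambda G)$ tends to infinity with $\lambda$. Let $F_\lambda$ be the concatenation of $\lambda G$ followed by $F$. By stability, $c_\psi(1,F_\lambda)$ and $c_0(1,F_\lambda)$ tend to infinity as well.

The orbits of $F_\lambda$ that start in $\Delta$ lie in the class $w$. The remaining orbits belong to a compact family, near which $F_\lambda$ does not depend on $\lambda$. For an admissible $H$ sufficiently $C^2$-close to $F_\lambda$, the orbits near this family represent finitely many classes and have cappings of bounded action and index. Hence $\mathcal A(x)$ and $\psi(x)$ are bounded on them, uniformly in $\lambda$. For large $\lambda$ these orbits cannot appear in a cycle realizing the maximum in (\ref{eq:rational}), either for $\psi$ or for $0$. Both maxima may thus be taken over cycles supported on orbits in the class $w$, and so
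\[
c_\psi(1,F_\lambda)-c_0(1,F_\lambda)=\psi(w).
\]
Since $r^0_\psi(\lambda G)=0$, it follows that $|r^0_\psi(f)-\psi(w)|\leq C$, with $C$ independent of the push. Apply this to $f^k$, which is a push along $w^k$, divide by $k$, and let $k\to\infty$.
\end{proof}

\subsection{Passing to higher dimensions.}
Let $m=n-1\geq1$.

\begin{claim}\label{clm:product}
For every $f\in\Ham(P)$ we have $r_\psi(f\times\id_N)=r^0_\psi(f)$.
\end{claim}
\begin{proof}
Let $H$ be admissible on $S^2$, and let $G$ be a $C^2$-small perfect Morse function on $N$. Then $H\oplus G$ is admissible, and a product of regular Floer data is regular. For such data $CF(H\oplus G)=CF(H)\otimes CF(G)$, and $\iota_{H\oplus G}(e)=\iota_H(e_S)\otimes\iota_G(e_N)$. The differential of $CF(G)$ vanishes by parity. Hence
\[
c_\psi(e,H\oplus G)=c_\psi(e_S,H)+\nu_0(\iota_G(e_N)).
\]
The last term depends neither on $H$ nor on $\psi$. Subtract the same identity for $\psi=0$, pass to the limit, and homogenize.
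\end{proof}

\begin{claim}\label{clm:cutoff}
For every $f\in\Ham(P)$ there exists $\varphi\in\Ham(P\times B)$ such that $r_\psi(\varphi)=r^0_\psi(f)$ for all $\psi\in\cQ$.
\end{claim}
\begin{proof}
As in \cite{BEP}, we use the fact that the sets $W_{ij}$ cover the complement of the Clifford torus, which is contained in $B$. Choose a partition of unity $\chi_0,\dots,\chi_l$ on $N$ by functions of the toric moment map, such that $\chi_0$ is supported in $B$ and every other $\chi_k$ is supported in some $W_{ij}$. Let $F$ generate $f$, and let $\varphi_k^t$ be the flow of $(\chi_0+\cdots+\chi_k)\cdot F$. Then $\varphi:=\varphi^1_0$ belongs to $\Ham(P\times B)$, and $\varphi^1_l=f\times\id_N$.

All these flows preserve the moment map. The path $(\varphi^t_{k-1})^{-1}\varphi^t_k$, $t\geq0$, is generated by $(\chi_kF_t)\circ\varphi^t_{k-1}$, which is therefore supported in a single set $P\times W_{ij}$. By Corollary~\ref{cor:vanishing}(c), $r_\psi$ vanishes on $(\varphi^1_{k-1})^{-d}(\varphi^1_k)^d$ for every $d\geq1$. Thus $d\cdot|r_\psi(\varphi^1_k)-r_\psi(\varphi^1_{k-1})|$ is bounded by the defect of $r_\psi$, and so $r_\psi(\varphi^1_k)=r_\psi(\varphi^1_{k-1})$. The claim now follows from Claim~\ref{clm:product}.
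\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qm}]
By Corollary~\ref{cor:vanishing}, $r_\psi$ is a homogeneous quasimorphism on $\Ham(U)$ and satisfies (i). Property (ii) follows from (\ref{eq:Lipschitz}). For (iii), apply Claim~\ref{clm:cutoff} to a push along $w$ and use Claim~\ref{clm:push}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:norm}]
The inclusion of $\Ham(P\times B)$ into $\Ham(U)$ takes autonomous elements to autonomous elements and does not increase Hofer's distance. Choose $\psi\in\cQ$ and $w$ with $c:=\psi(w)>0$, and let $C>0$ bound the defect of $r_\psi$. If $\varphi_1,\dots,\varphi_k$ are autonomous, then $|r_\psi(\varphi_1\cdots\varphi_k)|\leq Ck$ by (i). By (ii) and (iii),
\[
d_H(\varphi_w^j,\varphi_1\cdots\varphi_k)\geq c\,j-C\,k.
\]
In particular $\|\varphi_w^j\|_{\aut}\geq cj/C$, so the autonomous norm is unbounded.

Since $\cQ$ spans an infinite-dimensional space, for every $d$ there are $\psi_1,\dots,\psi_d\in\cQ$ and $w_1,\dots,w_d\in\pi_1(P)$ such that the matrix $(\psi_i(w_j))$ is invertible. Define $\Phi(k):=\varphi_{w_1}^{k_1}\cdots\varphi_{w_d}^{k_d}$ for $k\in\Z^d$. This map is Lipschitz, because the autonomous metric is bi-invariant. On the other hand, $r_{\psi_i}(\Phi(k)^{-1}\Phi(k'))$ differs from $\sum_j\psi_i(w_j)(k'_j-k_j)$ by a bounded amount, and its absolute value is at most a constant times $\|\Phi(k)^{-1}\Phi(k')\|_{\aut}$. Hence $\Phi$ is a quasi-isometric embedding.
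\end{proof}

\end{document}
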